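\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\vu}{{\bf u}}
\newcommand{\vU}{{\bf U}}
\newcommand{\vV}{{\bf V}}
\newcommand{\vn}{{\bf n}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Relative energy, free capillary surfaces, and the nonlinear equations of sound in bubbly liquids}
\author{Claude}
\date{Autonomous unpublished manuscript}
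\maketitle

\begin{abstract}
We derive the nonlinear equations of Caflisch, Miksis, Papanicolaou and Ting for sound in a bubbly liquid from the compressible Euler system with $N$ free capillary surfaces. Finite energy weak solutions converge as $N\to\infty$, on any time interval on which the limit system has a regular solution. The bubbles are not constrained to remain spherical, their oscillations may be large, and their centres may be independent random points. The result also covers consistent approximations, which exist globally in time. The main tool is a relative energy inequality for the free boundary problem.
\end{abstract}

\section{Introduction}

The \emph{relative energy} method, which goes back to Dafermos \cite{Da}, compares a solution of low regularity with a smooth function. Feireisl, Jin and Novotn\'y \cite{FJN} observed that, for a compressible fluid, this comparison is available for every finite energy weak solution and every pair of smooth test functions. The test functions need not solve any equation. We use this freedom to study a liquid containing many gas bubbles.

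The standard nonlinear model of sound in such a liquid couples a wave equation to the Rayleigh--Plesset equation. It was proposed on physical grounds by van Wijngaarden \cite{vW}. Caflisch, Miksis, Papanicolaou and Ting \cite{CMPT} obtained it by a formal nonlinear version of Foldy's method \cite{Fo}, and Caflisch \cite{Ca2} studied its solutions. To our knowledge, the rigorous derivations concern only the linearized problem, where the bubbles are fixed inclusions of high contrast. We refer to Ammari and Zhang \cite{AZ} and Ammari et al.\ \cite{ACCS} for the time-harmonic case, and to Mukherjee and Sini \cite{MS} for the time domain. Hillairet, Mathis and Seguin \cite{HMS} derived a different, viscous, model of bubbly flow in one space dimension. For clouds of rigid particles with the same relation between number and radius, see Bravin et al.\ \cite{BFRZ} and H\"ofer, Mecherbet and Schubert \cite{HoMS}.

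We take the equilibrium radius of a bubble as the unit of length and write $y\in\R^3$ for the space variable. Let $\ep$ be the ratio of this radius to the wavelength, so that $x=\ep y$ is the macroscopic variable. In the regime of \cite{CMPT}, the number of bubbles is $N=1/\ep$. They occupy sets $\Omega_1(t),\dots,\Omega_N(t)$. In the complement $D(t)$, the density $\vr$ and the velocity $\vu$ of the liquid obey the \emph{Euler system}
\begin{equation}\label{i1}
\partial_t\vr+\Div(\vr\vu)=0,\qquad
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\ep^{-2}\nabla p(\vr)=\vr\nabla F_\ep .
\end{equation}
Here $F_\ep(t,y)=F(t,\ep y)$ is a given source of sound. Each surface $\partial\Omega_i$ moves with the liquid, and
\begin{equation}\label{i2}
\ep^{-2}p(\vr)=g(|\Omega_i|)-\sigma\kappa\quad\mbox{on }\partial\Omega_i ,
\end{equation}
where $g$ is the gas pressure, $\sigma>0$ the surface tension, and $\kappa$ the sum of the principal curvatures. The mixture is initially at rest:
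\begin{equation}\label{i3}
\Omega_i(0)=B(y_i,1),\quad y_i=X_i/\ep,\qquad \vr(0)=1,\ \vu(0)=0\ \mbox{ in }D(0).
\end{equation}
If the points $X_i$ are distributed with density $\theta$, the \emph{effective system} for the pressure $P(t,x)$ and the radius $R(t,x)$ is
\begin{equation}\label{i4}
\partial_t^2P-\Delta_xP=\frac{4\pi}{3}\theta\,\partial_t^2(R^3)-\Delta_xF,\qquad
R\,\partial_t^2R+\frac32(\partial_tR)^2=p_b(R)-P,
\end{equation}
where $p_b(R)=g(4\pi R^3/3)-2\sigma/R$.

We prove that (\ref{i4}) is the limit of (\ref{i1})--(\ref{i3}). There are two obstacles. First, the relative energy is not positive, because an accelerating surface has Rayleigh--Taylor unstable modes. Surface tension leaves only finitely many of them, and we control these by the equation of continuity. Second, a weak solution may send droplets into a bubble. There the test velocity cannot be nearly solenoidal, and the droplets produce an error with a factor $1/\ep$. We overcome this by constructing test functions that solve the problem to a high order in $\ep$. The isoperimetric inequality then makes the droplets negligible.

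Several ideas are borrowed. The two functionals that measure the distance between surfaces, and the use of slicing to estimate them, are those of Fischer and Hensel \cite{FH} for viscous incompressible fluids. Giesselmann and Tzavaras \cite{GT} compensated a non-convex relative energy by the equation of continuity. The splitting into low and high spherical harmonics is familiar from Fuglede \cite{Fu}, and the equations for the shape modes are due to Plesset \cite{Pl}. The strategy of absorbing negative powers of $\ep$ by a high-order approximation is that of Caflisch \cite{Ca1} and Grenier \cite{Gr}.

Section \ref{w} defines weak solutions and states the main theorem, which is proved in Section \ref{p}. Section \ref{a} applies it to random clouds and to approximate solutions.

\section{Main results}\label{w}

The liquid obeys Tait's law and the gas is polytropic:
\begin{equation}\label{w1}
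p(\vr)=\frac{\vr^\gamma-1}{\gamma},\qquad g(V)=g_0V^{-\gamma_g}-p_0,\qquad g(4\pi/3)=2\sigma,
\end{equation}
with $\gamma,\gamma_g>1$, $g_0>0$ and $p_0\ge0$. The corresponding potentials are
\[
H(\vr)=\frac{\vr^\gamma-1-\gamma(\vr-1)}{\gamma(\gamma-1)},\qquad
G(V)=\frac{g_0V^{1-\gamma_g}}{\gamma_g-1}+p_0V .
\]
We take $F\in C^\infty_c((0,\infty)\times\R^3)$. The centres $X_i$ may depend on $N$. They lie in a fixed compact set $\mathcal K$ and satisfy
\begin{equation}\label{w2}
\frac1N\sum_j\delta_{X_j}\rightharpoonup\theta\dd x,\quad\theta\in L^\infty,\qquad
\sup_N\max_i\frac1N\sum_{j\ne i}|X_i-X_j|^{-4/3}<\infty .
\end{equation}
We write $a\lesssim b$ if $a\le Cb$, with $C$ independent of $N$, of $i$, and of the weak solution.

\subsection{Finite energy weak solutions to the free boundary problem}

For a set $\Omega$ of finite perimeter, $\partial\Omega$ denotes the reduced boundary and $\vn$ the outer normal. We put ${\rm div}_\tau\varphi=(\mathbb I-\vn\otimes\vn):\nabla\varphi$.

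\medskip\noindent
{\bf Definition 2.1} {\it A \emph{finite energy weak solution} of (\ref{i1})--(\ref{i3}) on $[0,T_N]$ consists of measurable $\vr\ge0$, $\vu$ and disjoint sets $\Omega_i(t)$ with the following properties.
\begin{itemize}
\item The maps $t\mapsto1_{\Omega_i(t)}$ are continuous in $L^1(\R^3)$, $\vr=0$ in $\bigcup_i\Omega_i(t)$, and the initial values are given by (\ref{i3}).
\item The energy
\[
E=\int\frac12\vr|\vu|^2\dd y+\ep^{-2}\int_DH(\vr)\dd y+\sum_i\Big(G(|\Omega_i|)+\sigma\,{\rm Per}(\Omega_i)\Big)
\]
belongs to $L^\infty(0,T_N)$, and for a.a.\ $\tau$
\begin{equation}\label{w3}
E(\tau)\le E(0)+\int_0^\tau\!\!\int\vr\vu\cdot\nabla F_\ep\dd y\dd t .
\end{equation}
\item For any $\psi\in C^\infty_c([0,T_N]\times\R^3)$ and a.a.\ $\tau$,
\begin{equation}\label{w4}
\Big[\int\vr\psi\dd y\Big]_0^\tau=\int_0^\tau\!\!\int\big(\vr\partial_t\psi+\vr\vu\cdot\nabla\psi\big)\dd y\dd t .
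\end{equation}
\item For any $\varphi\in C^\infty_c([0,T_N]\times\R^3;\R^3)$ and a.a.\ $\tau$,
\begin{align}
\Big[\int\vr\vu\cdot\varphi\dd y\Big]_0^\tau
&=\int_0^\tau\!\!\int_D\Big(\vr\vu\cdot\partial_t\varphi+\vr\vu\otimes\vu:\nabla\varphi+\frac{p(\vr)}{\ep^2}\Div\varphi+\vr\nabla F_\ep\cdot\varphi\Big)\dd y\dd t\nonumber\\
&\quad+\sum_i\int_0^\tau\Big(g(|\Omega_i|)\int_{\Omega_i}\Div\varphi\dd y-\sigma\int_{\partial\Omega_i}{\rm div}_\tau\varphi\dd S\Big)\dd t .\label{w5}
\end{align}
\end{itemize}}

\noindent{\bf Remark 2.1} {\it Classical solutions of finite energy belong to this class. The kinematic boundary condition is contained in (\ref{w4}). The definition allows vorticity, shocks, jets and changes of topology.}

\subsection{Finite energy weak solutions converge to the effective solution}

Let $\phi_{\rm in}$ solve $(\partial_t^2-\Delta_x)\phi_{\rm in}=\partial_tF$ and vanish for $t\le0$. The incident pressure is $P_{\rm in}=F-\partial_t\phi_{\rm in}$. We call $(P,R)$ a \emph{regular solution} of (\ref{i4}) on $[0,T]$ if
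\begin{itemize}
\item $R>0$, $\partial_tR$ and $\partial_t^2R$ are continuous on $(-\infty,T]\times\mathcal K$, and $R=1$ for $t\le0$;
\item the second equation in (\ref{i4}) holds on $\mathcal K$;
\item the first one holds in the integral form
\begin{equation}\label{w6}
P(t,x)=P_{\rm in}(t,x)+\int\frac{\partial_tq(t-|x-x'|,x')}{|x-x'|}\,\theta(x')\dd x',\qquad q=R^2\partial_tR .
\end{equation}
\end{itemize}

\begin{Theorem}\label{T1}
Assume (\ref{w1}) and (\ref{w2}), and let $(P,R)$ be a regular solution of (\ref{i4}) on $[0,T]$. For each $N$, let $(\vr,\vu,\Omega_i)$ be a finite energy weak solution of (\ref{i1})--(\ref{i3}) on $[0,T_N]$, $T_N\le T$.

Then, as $N\to\infty$, uniformly with respect to the choice of these solutions,
\begin{equation}\label{w7}
\sup_{t\le T_N}\ \max_i\ \big|\Omega_i(t)\,\triangle\,B(y_i,R(t,X_i))\big|\to0,
\end{equation}
and, for any $M>0$,
\begin{equation}\label{w8}
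\mathop{\rm ess\,sup}_{t\le T_N}\int_{|x|<M}\Big|\ep^{-2}\big(1_D\,p(\vr)\big)(t,x/\ep)-P(t,x)\Big|\dd x\to0 .
\end{equation}
\end{Theorem}

\noindent{\bf Remark 2.2} {\it No smallness of $F$, $\theta$, $T$ or $1/\sigma$ is required. The proof also shows that every bubble is within $O(\ep^{1/2})$, in the sense of (\ref{w7}), of the ball given by the discrete system (\ref{p6}).}

\medskip\noindent
{\bf Remark 2.3} {\it We do not prove that an exact weak solution exists on the whole of $[0,T]$. Section \ref{ca} extends the theorem to consistent approximations and shows that these do exist on $[0,T]$.}

\section{Proof of the main result}\label{p}

Throughout, $N$ is large.

\subsection{The relative energy inequality}

Let $\Phi(t,y)$ be smooth, compactly supported in $y$, and zero for $t\le0$. Define
\begin{equation}\label{p1}
\vU=\nabla\Phi,\qquad h=F_\ep-\partial_t\Phi-\tfrac12|\vU|^2,\qquad H'(r)=\ep^2h,\qquad\tilde P=\ep^{-2}p(r),
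\end{equation}
and assume $1/2\le r\le3/2$. With $D_t=\partial_t+\vU\cdot\nabla$, we have $D_t\vU=\nabla F_\ep-\nabla h$ and $D_t\tilde P=rD_th$. The residual in the equation of continuity is
\begin{equation}\label{p2}
\cN_0=-\frac{\partial_tr+\Div(r\vU)}{r}=-\Delta\Phi-\frac{\ep^2D_th}{p'(r)},\qquad p'(r)=1+(\gamma-1)\ep^2h .
\end{equation}
The function $H(\vr|r)=H(\vr)-H'(r)(\vr-r)-H(r)$ satisfies
\begin{equation}\label{p3}
|\vr-r|\lesssim H(\vr|r)^{1/2}+H(\vr|r),\qquad p(\vr)-p(r)-p'(r)(\vr-r)=(\gamma-1)H(\vr|r).
\end{equation}
For a set $\Omega$ and a vector field $\vV$, put
\begin{align*}
J(t,\Omega)&=\int_\Omega\tilde P\dd y+G(|\Omega|)+\sigma\,{\rm Per}(\Omega),\\
K_{\vV}(t,\Omega)&=\int_\Omega\big(\partial_t\tilde P+\Div(\tilde P\vV)\big)\dd y-g(|\Omega|)\int_\Omega\Div\vV\dd y+\sigma\int_{\partial\Omega}{\rm div}_\tau\vV\dd S .
\end{align*}
Thus $K_\vV$ is the time derivative of $J$ when $\Omega$ is transported by $\vV$. Given smoothly moving sets $B_i(t)$ with $B_i(0)=\Omega_i(0)$, we define the \emph{relative energy}
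\[
\mathcal E=\int\frac12\vr|\vu-\vU|^2\dd y+\ep^{-2}\int_DH(\vr|r)\dd y+\sum_i\big(J(t,\Omega_i)-J(t,B_i)\big).
\]

\begin{Proposition}\label{P1}
Any finite energy weak solution satisfies $\mathcal E(\tau)\le\int_0^\tau\mathcal R\dd t$ for a.a.\ $\tau$, where
\begin{align}
\mathcal R={}&-\int\vr(\vu-\vU)\otimes(\vu-\vU):\nabla\vU\dd y-\frac{\gamma-1}{\ep^2}\int_DH(\vr|r)\,\Div\vU\dd y\nonumber\\
&+\frac1{\ep^2}\int_D(\vr-r)p'(r)\cN_0\dd y+\sum_i\Big(K_\vU(t,\Omega_i)-\frac{\rm d}{{\rm d}t}J(t,B_i)\Big).\label{p4}
\end{align}
\end{Proposition}

\noindent{\bf Proof.} We follow \cite{FJN}. Since $rH'(r)-H(r)=p(r)$,
\[
\mathcal E=E-\int\vr\vu\cdot\vU+\int\vr\Big(\frac12|\vU|^2-h\Big)+\int_{\R^3}\tilde P-\sum_iJ(t,B_i),
\]
and $\mathcal E(0)=0$. We use (\ref{w3}) for the first term, (\ref{w5}) with $\varphi=\vU$ for the second, and (\ref{w4}) with $\psi=\frac12|\vU|^2-h$ for the third. The derivative of the fourth is $\int_{\R^3}(\partial_t\tilde P+\Div(\tilde P\vU))$, and we split this integral between $D$ and the sets $\Omega_i$.

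The integrals over $\Omega_i$ and $\partial\Omega_i$ add up to $K_\vU(t,\Omega_i)$. As $D_t\vU=\nabla F_\ep-\nabla h$, those over $D$ add up to
\[
-\int\vr(\vu-\vU)\otimes(\vu-\vU):\nabla\vU-\int_D\Big((\vr-r)D_th+\frac{p(\vr)-p(r)}{\ep^2}\Div\vU\Big).
\]
Inserting $D_th=-\ep^{-2}p'(r)(\Div\vU+\cN_0)$ and using (\ref{p3}) gives (\ref{p4}). \hfill$\Box$

\subsection{A discrete system for the radii}

Put $d_{ij}=|X_i-X_j|$. Hypothesis (\ref{w2}) implies $d_{ij}\gtrsim\ep^{3/4}$, and hence
\begin{equation}\label{p5}
|y_i-y_j|\gtrsim\ep^{-1/4},\qquad\sum_{j\ne i}\frac1{|y_i-y_j|}\lesssim1,\qquad\sum_{j\ne i}\frac1{|y_i-y_j|^2}\lesssim\ep^{1/2}.
\end{equation}
For functions $m_j(t)$ vanishing for $t\le0$, let
\[
(\cA m)_i(t)=\frac1N\sum_{j\ne i}\frac{m_j(t-d_{ij})}{d_{ij}},\qquad\|m\|_\lambda=\max_j\sup_te^{-\lambda t}|m_j(t)| .
\]
Since $e^{-\lambda d}\le(\lambda d)^{-1/3}$, hypothesis (\ref{w2}) also gives
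\begin{equation}\label{pA}
\|\cA m\|_\lambda\lesssim\lambda^{-1/3}\|m\|_\lambda .
\end{equation}
Consider the delay system
\begin{equation}\label{p6}
R_i'=\frac{q_i}{R_i^2},\qquad\frac{q_i'}{R_i}-\frac{q_i^2}{2R_i^4}=p_b(R_i)-P_{\rm in}(t,X_i)-(\cA q')_i,
\end{equation}
with $R_i=1$, $q_i=0$ for $t\le0$. The left side of the second equation equals $R_iR_i''+\frac32(R_i')^2$.

\begin{Lemma}\label{L1}
System (\ref{p6}) has a smooth solution on $[0,T]$. There are constants $R_\pm$ with $0<R_-\le R_i\le R_+$, and each derivative of $R_i$ is bounded uniformly in $i$ and $N$. Moreover,
\[
\max_i\sup_{t\le T}\big(|R_i(t)-R(t,X_i)|+|q_i'(t)-\partial_tq(t,X_i)|\big)\to0 .
\]
\end{Lemma}

\noindent{\bf Proof.} We first check that $\bar R_i=R(\cdot,X_i)$ and $\bar q_i=q(\cdot,X_i)$ solve (\ref{p6}) up to a uniform error $o(1)$. Split the kernel in $\cA$ and in (\ref{w6}) by a continuous cut-off at distance $\alpha$. The near parts are $O(\alpha^{1/3})$ by (\ref{w2}). In the far parts, the empirical measure is tested against an equicontinuous family, so the sums converge uniformly to the integrals.

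The delays are positive. Hence (\ref{p6}) has a smooth solution, by the method of steps, as long as $(R_i,q_i)$ stays in a fixed small neighbourhood of $(\bar R_i,\bar q_i)$. On such an interval,
\[
(q-\bar q)_i'=-R_i\big(\cA(q-\bar q)'\big)_i+O\big(|R_i-\bar R_i|+|q_i-\bar q_i|\big)+o(1).
\]
For large $\lambda$, integration in time gives $\|R-\bar R\|_\lambda+\|q-\bar q\|_\lambda\lesssim\lambda^{-1}\|(q-\bar q)'\|_\lambda$. Fixing $\lambda$ large and using (\ref{pA}), we get $\|(q-\bar q)'\|_\lambda=o(1)$. Thus the solution extends to $[0,T]$ and converges.

After $k$ differentiations, $q_i^{(k+1)}+R_i(\cA q^{(k+1)})_i$ is bounded in terms of lower derivatives. The remaining bounds follow from (\ref{pA}) by induction. \hfill$\Box$

\subsection{Construction of the test functions}

In this subsection all functions are smooth for $t\le T$. For $t\le0$, radii equal $1$, while potentials, sources and corrections vanish. The symbol $\cO(\mu)$ denotes a function which, together with each of its derivatives, is bounded by $C\mu$. The constant may depend on the order of the derivative. Near the $i$-th bubble we write $z=y-y_i$ and $\omega=z/|z|$.

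Let $\langle z\rangle=1+|z|$ and $W(y)=\ep+\sum_j\langle y-y_j\rangle^{-2}$. Comparing $y$ with the nearest centre and using (\ref{p5}), we find $\sum_j\langle y-y_j\rangle^{-1}\lesssim1$ and $W\lesssim1$. We use three classes of functions supported in $\{|y|\lesssim1/\ep\}$:
\begin{itemize}
\item $\phi\in\cX$ if $|\partial_t^k\phi|\lesssim1$ and $|\partial_t^k\nabla^\alpha\phi|\lesssim W$ for all $k$ and all $\alpha\ne0$;
\item $f\in\cY$ if $|\partial_t^k\nabla^\alpha f|\lesssim\ep^2W$ for all $k$ and $\alpha$;
\item $f\in\cZ$ if $f=\sum_jS_j(t,y-y_j)$, where $S_j=\cO(1)$ and $S_j(t,z)=0$ for $|z|\ge R_j(t)$.
\end{itemize}
The operator $\Box=\ep^2\partial_t^2-\Delta$ has the inverse
\[
\Box^{-1}f(t,y)=\frac1{4\pi}\int\frac{f(t-\ep|y-y'|,y')}{|y-y'|}\dd y',
\]
which commutes with derivatives. By (\ref{p2}), $\cN_0=\Box\Phi-\ep^2\partial_tF_\ep+Q(\Phi)$, where
\[
Q(\Phi)=\ep^2\Big(\frac12\partial_t|\nabla\Phi|^2-\nabla\Phi\cdot\nabla h\Big)+\ep^4\,\frac{(\gamma-1)hD_th}{1+(\gamma-1)\ep^2h}.
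\]
Every term of $Q$ contains either $\ep^2$ times a spatial derivative of $\Phi$, or $\ep^4$. Therefore
\begin{equation}\label{p7}
Q(\Phi)\in\cY,\qquad Q(\Phi+\phi)-Q(\Phi)\in\mu\cY\qquad\mbox{for }\Phi\in\cX,\ \phi\in\mu\cX,\ \mu\le1 .
\end{equation}

\begin{Lemma}\label{L2}
We have $\Box^{-1}\cY\subset\ep^{1/2}\cX$ and $\Box^{-1}\cZ\subset\cX$. If $f\in\cZ$ and $m_j=\frac1{4\pi}\int S_j\dd z$, then
\begin{equation}\label{p8}
\Box^{-1}f(t,y_i+z)=(-\Delta)^{-1}S_i(t,z)+(\cA m)_i(t)+\cO(\ep^{1/2})\qquad\mbox{for }|z|\le2R_+ .
\end{equation}
\end{Lemma}

\noindent{\bf Proof.} The support condition follows from the finite speed of propagation. On a ball of radius $C/\ep$,
\[
\int\frac{W(y')}{|y-y'|}\dd y'\lesssim\frac{\log N}{\ep},\qquad\int\frac{W(y')}{|y-y'|^2}\dd y'\lesssim1+\sum_j\langle y-y_j\rangle^{-1}\lesssim1 .
\]
For $f\in\cY$, this gives $|\Box^{-1}f|\lesssim\ep\log N$. Differentiating the kernel gives $|\nabla\Box^{-1}f|\lesssim\ep^2\log N\le\ep W\log N$. All further derivatives can be put on $f$.

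Let $f\in\cZ$ and $z=y-y_j$. For $|z|\le2R_+$ we have $\Box^{-1}S_j=(-\Delta)^{-1}S_j+O(\ep)$. For $|z|\ge2R_+$, Taylor's formula gives
\begin{equation}\label{p9}
\Box^{-1}S_j(t,z)=\frac{m_j(t-\ep|z|)}{|z|}+O\Big(\frac1{|z|^2}+\frac\ep{|z|}\Big).
\end{equation}
These formulas also apply to the derivatives of $S_j$, and spatial derivatives have zero integral. Summation over $j$ with the help of (\ref{p5}) completes the proof. \hfill$\Box$

\medskip
We look for reference bubbles $B_i(t)=\{|z|<a_i(t,\omega)\}$. The residuals in the two boundary conditions are the following functions of $(t,\omega)$, evaluated at $z=a_i\omega$:
\[
\cN_1=\partial_ta_i-\omega\cdot\nabla\Phi+a_i^{-1}\nabla_\omega a_i\cdot\nabla\Phi,\qquad
\cN_2=\tilde P-g(|B_i|)+\sigma\kappa .
\]
Fix a radial $\Theta\in C^\infty_c(B(0,R_-/2))$ with integral $1$, and let
\[
\Phi^0=\phi_{\rm in}(t,\ep y)-4\pi\,\Box^{-1}\sum_jq_j(t)\Theta(y-y_j)\in\cX .
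\]

\begin{Proposition}\label{P2}
There exist $\Phi\in\Phi^0+\ep^{1/2}\cX$ and $a_i=R_i+\cO(\ep^{1/2})$ such that $\cN_1,\cN_2=\cO(\ep^{40})$, $|\cN_0|\lesssim1$, and
\begin{equation}\label{p10}
|\cN_0|\lesssim\ep^{40}\quad\mbox{outside the sets }\{|z|<a_i-\ep\}.
\end{equation}
\end{Proposition}

\noindent{\bf Proof.} We show by induction on $k\ge1$ that, with $\mu=\ep^{k/2}$, there are $\Phi$, $a_i$ of the stated form satisfying
\begin{equation}\label{p11}
\cN_0\in\ep^{-1/2}\mu\,\cY+\cZ,\qquad\cN_1,\ \cN_2=\cO(\mu).
\end{equation}
The case $k=80$ proves the proposition. Indeed, a function in $\cZ$ vanishes to infinite order on the spheres $|z|=R_i$. It is therefore smaller than any power of $\ep$ within a distance $C\ep^{1/2}$ of them.

\begin{enumerate}
\item \emph{The case $k=1$.} By (\ref{p8}), any $\Phi\in\Phi^0+\ep^{1/2}\cX$ satisfies
\begin{equation}\label{p12}
\Phi=\phi_{\rm in}(t,X_i)-(\cA q)_i-\frac{q_i}{|z|}+\cO(\ep^{1/2})\qquad\mbox{for }R_-/2\le|z|\le2R_+ .
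\end{equation}
Moreover, $\tilde P=h+\cO(\ep^2)$. For $\Phi=\Phi^0$ and $a_i=R_i$, the two equations (\ref{p6}) thus give $\cN_1,\cN_2=\cO(\ep^{1/2})$. The assertion on $\cN_0$ follows from (\ref{p7}).

\item \emph{Linearization.} Assume (\ref{p11}). If we add $\phi\in\mu\cX$ to $\Phi$ and $\eta_i=\cO(\mu)$ to $a_i$, then, by (\ref{p12}) and Taylor's formula, $\cN_\alpha$ changes by $L_\alpha(\phi,\eta_i)+\cO(\mu\ep^{1/2})$, $\alpha=1,2$. Here, with $R=R_i$ and $\phi$ evaluated on $|z|=R$,
\begin{align*}
L_1(\phi,\eta)&=\partial_t\eta+2\frac{R'}R\eta-\omega\cdot\nabla\phi,\\
L_2(\phi,\eta)&=-\partial_t\phi-R'\omega\cdot\nabla\phi-R''\eta-g'\Big(\frac{4\pi R^3}3\Big)R^2\!\int_{S^2}\eta\dd\omega-\frac\sigma{R^2}(\Delta_\omega+2)\eta .
\end{align*}
Let $f$ be the part of $\cN_0$ that lies in $\ep^{-1/2}\mu\cY$, and set $\phi_1=-\Box^{-1}f\in\mu\cX$. It remains to cancel the boundary terms
\[
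-k_\alpha:=\cN_\alpha+L_\alpha(\phi_1,0)=\cO(\mu).
\]

\item \emph{The boundary correction.} A subscript $l$ denotes the component in the spherical harmonics of degree $l$. We seek harmonic functions
\[
\psi_i=\sum_lb_l(t,\omega)\Big(\frac{R_i}{|z|}\Big)^{l+1},\qquad|z|\ge R_i,
\]
and put $m_i=R_ib_0$, where the index $i$ on $b_l$ is omitted. The equations $L_\alpha(\psi_i+(\cA m)_i,\eta_i)=k_\alpha$ become
\begin{align*}
\eta_l'+2\frac{R'}R\eta_l+\frac{l+1}Rb_l&=k_{1,l},\\
-b_l'+\Big(\frac{\sigma l(l+1)}{R^2}+c_l\Big)\eta_l&=k_{2,l}+\delta_{l0}(\cA m')_i,
\end{align*}
with $c_l=-R''-2\sigma R^{-2}-4\pi\delta_{l0}\,g'R^2=\cO(1)$.

For $l\ge1$, consider $e_l=(l+1)R^{-1}\|b_l\|^2+\sigma l(l+1)R^{-2}\|\eta_l\|^2$, with norms in $L^2(S^2)$. The leading terms in $e_l'$ cancel, so that
\[
e_l'\lesssim e_l+l^2\big(\|k_{1,l}\|^2+\|k_{2,l}\|^2\big)
\]
uniformly in $l$. The data decay faster than any power of $l$. Hence so do $b_l$, $\eta_l$ and, by the equations, their time derivatives.

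For $l=0$ the bubbles are coupled. By (\ref{pA}), the system is a contraction for the unknowns $(\eta_0',b_0')$ in the norm $\|\cdot\|_\lambda$, with $\lambda$ large. Higher derivatives are bounded as in Lemma \ref{L1}. Altogether, $\eta_i,\psi_i=\cO(\mu)$.

\item \emph{The new residuals.} Extend $\psi_i$ smoothly into the ball by Seeley's operator \cite{Se} in the variable $z/R_i(t)$, and put $S_i=-\Delta\psi_i$. Then $\sum_iS_i\in\mu\cZ$, $(-\Delta)^{-1}S_i=\psi_i$, and $\frac1{4\pi}\int S_i=m_i$. Let $\phi_2=\Box^{-1}\sum_iS_i\in\mu\cX$.

We add $\phi_1+\phi_2$ to $\Phi$ and $\eta_i$ to $a_i$. By (\ref{p8}), the new boundary residuals are $\cO(\mu\ep^{1/2})$. By (\ref{p7}), the new $\cN_0$ lies in $\mu\cY+\cZ$. This is (\ref{p11}) for $k+1$. \hfill$\Box$
\end{enumerate}

From now on, $\Phi$ and $B_i$ are those of Proposition \ref{P2}. All derivatives of $\vU$ and $\tilde P$ are bounded uniformly in $N$, and $r=1+O(\ep^2)$.

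\subsection{Estimates for one bubble}

Fix $i$ and $t$, and omit them from the notation. Put $s=|z|-a(\omega)$ and $\nu=\nabla s/|\nabla s|$, so that $\nu=\omega+O(\ep^{1/2})$ near $\partial B$. We choose two smooth cut-off functions with values in $[0,1]$:
\begin{itemize}
\item $\chi$ is even, vanishes for $|s|\ge R_-/4$, and $1-\chi(s)$ is comparable to $\min\{s^2,1\}$;
\item $\beta$ has compact support in $(0,\infty)$ and equals $1$ on $[R_-/2,2R_+]$.
\end{itemize}
Let $\xi=\chi(s)\nu$. For a set $\Omega$ of finite perimeter and $f=1_\Omega-1_B$, define
\[
\cT=\int_{\partial\Omega}(1-\xi\cdot\vn)\dd S,\qquad
\cV=\int|f|\min\{|s|,1\}\dd y,\qquad
\cV^{\rm far}=\int_{|s|\ge\ep}|f|\dd y .
\]
Note that
\begin{equation}\label{p13}
1-\xi\cdot\vn=1-\chi+\tfrac12\chi|\vn-\nu|^2,\qquad{\rm Per}(\Omega)=\cT+\int_\Omega\Div\xi\dd y .
\end{equation}

\begin{Lemma}\label{L3}
Let $\|f\|_{L^1}\le\ep^{18}$. Then
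\begin{equation}\label{p14}
\|f\|_{L^1}^2\lesssim\cV,\qquad\cV^{\rm far}\lesssim\ep^4(\cT+\cV).
\end{equation}
For any $\delta>0$ there are finitely many smooth functions $\zeta_m(z)$, supported in ${\rm supp}\,\beta(|z|)$ and independent of $i,t,N$, such that for $N\ge N(\delta)$
\begin{equation}\label{p15}
\cV\le\delta\cT+C\sum_m\Big|\int f\zeta_m\dd y\Big|^2 .
\end{equation}
\end{Lemma}

\noindent{\bf Proof.} For $0<\alpha\le1$ we have $\|f\|_{L^1}\lesssim\alpha+\cV/\alpha$, which gives the first bound. For the second, multiply $f$ by a cut-off that vanishes for $|s|\le\ep/2$ and equals $1$ for $|s|\ge\ep$. By (\ref{p13}), the product has total variation $\lesssim\ep^{-2}(\cT+\cV)$. Sobolev's inequality for $BV$ functions bounds $(\cV^{\rm far})^{2/3}$ by the same quantity, while $(\cV^{\rm far})^{1/3}\le\ep^6$.

To prove (\ref{p15}), use $(\omega,s)$ as coordinates in the layer $\Lambda=\{|s|<\ep\}$. In these coordinates,
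\[
-D_s1_\Omega=|z|^{-2}\,\vn\cdot\omega\dd S,\qquad|D_\omega1_\Omega|\lesssim|\vn-\nu|\dd S ,
\]
where ${\rm d}S$ is the surface measure of $\partial\Omega$. The measure $D_s1_\Omega$ is the integral over $\omega$ of the derivatives of the one-dimensional slices, see \cite[Section 3.11]{AFP}. Put $\eta(\omega)=\int_{-\ep}^\ep f\dd s$.

If a slice of $1_\Omega$ is non-increasing in $s$, then $\int_{-\ep}^\ep|f||s|\dd s=\eta^2/2$. Any other slice has an upward jump. At such a jump $\vn\cdot\omega<0$, and so $1-\xi\cdot\vn\ge1/2$. These slices therefore have measure $\lesssim\cT$, and each contributes at most $\ep^2$. Consequently,
\begin{equation}\label{p16}
\cV\lesssim\|\eta\|_{L^2}^2+\ep^2\cT+\cV^{\rm far}.
\end{equation}

Let $\Pi$ be the projection on the spherical harmonics of degree at most $L$, with orthonormal basis $Y_m$. The field ${\bf v}=\nabla_\omega\Delta_\omega^{-1}(\eta-\Pi\eta)$ satisfies $\|{\bf v}\|_{L^2}\le\|\eta\|_{L^2}/L$. Since $|\eta|\le\ep$, elliptic regularity gives $\|{\bf v}\|_{L^\infty}\le C_L\ep$. Integrating by parts in $\omega$,
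\[
\|\eta-\Pi\eta\|_{L^2}^2=\int_\Lambda1_\Omega\,{\rm div}_\omega{\bf v}\dd\omega\dd s
\lesssim\cT^{1/2}\Big(\int_{\partial\Omega\cap\Lambda}|{\bf v}|^2\dd S\Big)^{1/2}.
\]
In $\Lambda$ we have ${\rm d}S\le-C_1D_s1_\Omega+C_2(1-\xi\cdot\vn)\dd S$ for suitable constants. The total mass of $-D_s1_\Omega$ on each slice is at most $1$. Hence the last integral is $\lesssim\|{\bf v}\|_{L^2}^2+\|{\bf v}\|_{L^\infty}^2\cT$, and
\[
\|\eta\|_{L^2}^2\lesssim\|\Pi\eta\|_{L^2}^2+(L^{-2}+C_L\ep)\cT .
\]
Finally, let $\zeta_m=Y_m(\omega)|z|^{-2}\beta(|z|)$. Then $\big|\int\eta Y_m\dd\omega-\int f\zeta_m\dd y\big|\le C_L\cV^{\rm far}$. We insert these bounds in (\ref{p16}), use (\ref{p14}), and take first $L$ and then $N$ large. \hfill$\Box$

\begin{Lemma}\label{L4}
Let $\|f\|_{L^1}\le\ep^{18}$. Then
\begin{gather}
J(t,\Omega)-J(t,B)\ge\sigma\cT-C\cV-C\ep^{40},\label{p17}\\
\Big|K_\vU(t,\Omega)-\frac{\rm d}{{\rm d}t}J(t,B(t))\Big|\lesssim\cT+\cV+\ep^{40}.\label{p18}
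\end{gather}
\end{Lemma}

\noindent{\bf Proof.} By (\ref{p13}) and Taylor's formula for $G$,
\[
J(t,\Omega)-J(t,B)=\sigma\cT+\int f\big(\tilde P-g(|B|)+\sigma\,\Div\xi\big)\dd y+O(\|f\|_{L^1}^2).
\]
The function in brackets is bounded, Lipschitz, and equal to $\cN_2$ on $\partial B$. It is therefore $O(\ep^{40}+\min\{|s|,1\})$, and (\ref{p17}) follows from (\ref{p14}).

The field $\vV=\vU+\cN_1\beta(|z|)\omega$ transports $B(t)$ exactly. Thus $\frac{\rm d}{{\rm d}t}J(t,B)=K_\vV(t,B)$, and $|K_\vU(t,\Omega)-K_\vV(t,\Omega)|\lesssim\ep^{40}(1+\cT)$. It remains to compare $K_\vV(t,\Omega)$ with $K_\vV(t,B)$.

We claim that $B$ is almost a critical point of $K_\vV$. Let $\Xi_\tau$ be the flow of $\vV$ from time $t$ to $t+\tau$, and let $\Psi_\lambda$ be the flow of an arbitrary smooth field ${\bf w}$. The first variation of $J$ at $B$ has density $\cN_2$. Hence
\[
\partial_\lambda J(t+\tau,\Xi_\tau\Psi_\lambda B)\big|_{\lambda=0}=\int_{\partial B}(\cN_2\circ\Xi_\tau)\det\nabla\Xi_\tau\ {\bf w}\cdot\vn\dd S .
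\]
Differentiating at $\tau=0$ shows that the first variation of $K_\vV$ at $B$ has a density of size $O(\ep^{40})$.

Next, we expand the product $g(|\Omega|)\int_\Omega\Div\vV$ about $B$. This gives
\[
K_\vV(t,\Omega)={\rm const}+\int_\Omega b\dd y+\int_{\partial\Omega}j(y,\vn)\dd S+O(\|f\|_{L^1}^2).
\]
Here $b$ is bounded and Lipschitz, and $j=\sigma(\mathbb I-\vn\otimes\vn):\nabla\vV$ is extended to be homogeneous of degree one in $\vn$. Put ${\bf k}=\chi(s)\nabla_\vn j(y,\nu)$. Euler's identity and Taylor's formula give $j(y,\vn)=\nabla_\vn j(y,\nu)\cdot\vn+O(|\vn-\nu|^2)$. By (\ref{p13}), it follows that $|j-{\bf k}\cdot\vn|\lesssim1-\xi\cdot\vn$. Therefore
\[
K_\vV(t,\Omega)-K_\vV(t,B)=\int f\,(b+\Div{\bf k})\dd y+O(\cT+\|f\|_{L^1}^2).
\]
For $\Omega=\Psi_\lambda B$ the error is $O(\lambda^2)$. So the trace of $b+\Div{\bf k}$ on $\partial B$ is the density of the first variation. Hence $b+\Div{\bf k}=O(\ep^{40}+\min\{|s|,1\})$, which proves (\ref{p18}). \hfill$\Box$

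\subsection{Proof of Theorem \ref{T1}}

Let $f_i$, $\cT_i$, $\cV_i$, $\cV_i^{\rm far}$ be the above quantities for $\Omega=\Omega_i(t)$, and put
\[
\cD=\int\frac12\vr|\vu-\vU|^2\dd y+\ep^{-2}\int_DH(\vr|r)\dd y+\sum_i(\cT_i+\cV_i).
\]
The function $v(t)=\sum_i\|f_i\|_{L^1}$ is continuous and vanishes at $t=0$. Let $[0,\tau_*]\subset[0,T_N]$ be the largest interval on which $v\le\ep^{18}$. We work on this interval.

\begin{enumerate}
\item \emph{A preliminary bound.} We have $|\nabla F_\ep|\lesssim\ep$, and $F_\ep$ is supported in a set of volume $O(\ep^{-3})$. Hence $\int\vr\vu\cdot\nabla F_\ep\lesssim E+\ep^{-1}$. As $E(0)\lesssim N$, inequality (\ref{w3}) gives $E\lesssim\ep^{-1}$, and so $\int_DH(\vr)\lesssim\ep$.

The sets $A_i={\rm supp}\,\beta(|y-y_i|)$ are disjoint and have bounded volume. Thus
\begin{equation}\label{p19}
\int_{A_i\cap D}\big(\vr+H(\vr|r)\big)\dd y\lesssim1 .
\end{equation}

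\item \emph{The remainder.} The first two terms in (\ref{p4}) are $\lesssim\cD$. By (\ref{p18}), the last one is $\lesssim\cD+\ep^{39}$. For the third, (\ref{p3}) gives, for any $A\subset D$,
\[
\ep^{-2}\int_A|\vr-r|\dd y\lesssim\ep^{-1}|A|^{1/2}\cD^{1/2}+\cD .
\]
The part of $D$ where (\ref{p10}) does not apply is the liquid lying deep inside the reference bubbles. Its volume is at most $\sum_i\cV_i^{\rm far}\lesssim\ep^4\cD$, so it contributes $\lesssim\cD$. Elsewhere $|\cN_0|\lesssim\ep^{40}$, with support of volume $O(\ep^{-3})$. Proposition \ref{P1} now yields
\begin{equation}\label{p20}
\mathcal E(\tau)\lesssim\int_0^\tau\cD\dd t+\ep^{39}.
\end{equation}

\item \emph{The low modes.} Let $\tilde D=\R^3\setminus\bigcup_iB_i$. Then
\[
\vr-r1_{\tilde D}=(\vr-r)1_D-r\sum_kf_k .
\]
For a bounded function $b$ supported in $A_i$, this implies
\begin{equation}\label{p21}
\Big|\int(\vr-r1_{\tilde D})\,b\dd y+\int f_i\,b\dd y\Big|\lesssim\|b\|_{L^\infty}e_i,
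\end{equation}
where
\[
e_i=\int_{A_i\cap D}|\vr-r|\dd y+\ep^2\|f_i\|_{L^1}+\sum_{k\ne i}|\Omega_k\cap A_i| .
\]
By (\ref{p3}), (\ref{p19}) and (\ref{p14}), we have $\sum_ie_i^2\lesssim\ep^2\cD$.

Fix $\delta>0$ and the functions $\zeta_m$ of Lemma \ref{L3}, centred at $y_i$. Put
\[
M_{im}=\int(\vr-r1_{\tilde D})\zeta_m\dd y .
\]
We use (\ref{w4}) for $\vr$, and the bounds on $\cN_0$ and $\cN_1$ for $r1_{\tilde D}$. This gives, for a.a.\ $\tau$,
\[
M_{im}(\tau)=\int_0^\tau\!\!\int\Big(\vr(\vu-\vU)+(\vr-r1_{\tilde D})\vU\Big)\cdot\nabla\zeta_m\dd y\dd t+O(\ep^{40}).
\]
The first term is estimated by the Cauchy--Schwarz inequality and (\ref{p19}), and the second by (\ref{p21}) and (\ref{p14}). We obtain
\begin{equation}\label{p22}
\sum_{i,m}M_{im}(\tau)^2\le C_\delta\Big(\int_0^\tau\cD\dd t+\ep^{79}\Big).
\end{equation}

\item \emph{Gronwall's argument.} By (\ref{p17}), $\cD\le C\big(\mathcal E+\sum_i\cV_i+\ep^{39}\big)$, with $C$ independent of $\delta$. By (\ref{p15}) and (\ref{p21}),
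\[
\sum_i\cV_i\le\delta\cD+C_\delta\Big(\sum_{i,m}M_{im}^2+\ep^2\cD\Big).
\]
Fix $\delta$ small and then take $N$ large. With (\ref{p20}) and (\ref{p22}) we get $\cD(\tau)\lesssim\int_0^\tau\cD\dd t+\ep^{39}$. As $\cD$ is essentially bounded, it follows that
\begin{equation}\label{p23}
\cD(\tau)\lesssim\ep^{39}\quad\mbox{for a.a.\ }\tau\le\tau_* .
\end{equation}
Then (\ref{p14}) gives $v\lesssim(N\cD)^{1/2}\lesssim\ep^{19}$. By continuity of $v$, we conclude that $\tau_*=T_N$.

\item \emph{Passage to the limit.} Since $a_i=R_i+O(\ep^{1/2})$, we have
\[
|\Omega_i(t)\,\triangle\,B(y_i,R_i(t))|\lesssim\ep^{1/2}.
\]
Together with Lemma \ref{L1}, this proves (\ref{w7}).

For (\ref{w8}), all errors are measured in $L^1(\{|x|<M\})$, uniformly in time. The bubbles have total volume $O(\ep^2)$ in the variable $x$. By (\ref{p3}) and (\ref{p23}), we may thus replace $\ep^{-2}1_Dp(\vr)$ by $\tilde P$. Next, $\tilde P=F_\ep-\partial_t\Phi^0+O(\ep^{1/2}+W)$, and $W(x/\ep)$ has norm $O(\ep)$. By (\ref{p9}), $F_\ep-\partial_t\Phi^0$ equals
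\[
P_{\rm in}(t,x)+\frac1N\sum_j\frac{q_j'(t-|x-X_j|)}{|x-X_j|}
\]
up to an error $O(\ep)$. By Lemma \ref{L1}, we may replace $q_j'$ by $\partial_tq(\cdot,X_j)$. The part of the kernel within distance $\alpha$ of its singularity contributes $O(\alpha^2)$. The rest converges uniformly to the corresponding part of (\ref{w6}). This proves (\ref{w8}). \hfill$\Box$
\end{enumerate}

\section{Applications}\label{a}

We now verify hypothesis (\ref{w2}) for random centres, and then remove the need for an exact weak solution.

\subsection{Random clouds}

Let $X_1,X_2,\dots$ be independent points with a bounded density $\theta$ supported in $\mathcal K$. Their empirical measures converge to $\theta\dd x$ almost surely.

The probability that two of the first $2^k$ points are closer than $2^{-7k/10}$ is $O(2^{-k/10})$. By the Borel--Cantelli lemma, almost surely $d_{ij}\ge(2N)^{-7/10}$ for all distinct $i,j\le N$ and all large $N$.

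Given $X_i$, the variables $N^{-1}\min\{d_{ij}^{-4/3},(2N)^{14/15}\}$, $j\ne i$, are independent and bounded by $2N^{-1/15}$. The sum of their means is at most a constant $C_0$. By Chernoff's bound, their sum exceeds $2C_0+1$ with probability at most $\exp(-N^{1/15}/2)$. This is summable over $i\le N$ and $N$, so (\ref{w2}) holds almost surely. We arrive at:

\begin{Theorem}\label{T2}
Assume (\ref{w1}), and let the centres be independent with a bounded, compactly supported density $\theta$. Then the conclusions of Theorem \ref{T1} hold almost surely.
\end{Theorem}

\subsection{Consistent approximations}\label{ca}

Fix $N$. Following the terminology of \cite{FLMS}, we call a sequence $(\vr^k,\vu^k,\Omega_i^k)$ a \emph{consistent approximation} if it satisfies Definition 2.1 on $[0,T]$ with one exception. For each $\varphi$, identity (\ref{w5}) is required only up to an error that tends to zero as $k\to\infty$, uniformly in $\tau$.

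The proof of Theorem \ref{T1} uses (\ref{w5}) only once, with $\varphi=\vU$. It therefore applies unchanged as soon as the corresponding error is below $\ep^{39}$.

To construct such a sequence, choose increasing finite-dimensional spaces $\mathbb X_k\subset C_c^\infty(\R^3;\R^3)$. We require that, for each integer $n$, the elements of $\bigcup_k\mathbb X_k$ supported in $B(0,n)$ are $C^1$-dense in $C^\infty_c(B(0,n);\R^3)$. For $\vu\in C^1([0,T];\mathbb X_k)$ with flow $\Xi_t$, set
\[
\Omega_i(t)=\Xi_t(\Omega_i(0)),\qquad\vr(t)\circ\Xi_t=1_{D(0)}/\det\nabla\Xi_t .
\]
Then (\ref{w4}) holds exactly. We impose $\vu(0)=0$ and require (\ref{w5}) for all $\varphi\in C^1([0,T];\mathbb X_k)$, with the term
\begin{equation}\label{a1}
\frac1k\int_0^\tau\!\!\int_{\R^3}\partial_t\vu\cdot\varphi\dd y\dd t
\end{equation}
added to the left side.

The mass matrix is now positive definite. We obtain an ordinary differential equation, with locally Lipschitz right side, for $(\Xi-{\rm id},\vu)$ in $C^1_b(\R^3;\R^3)\times\mathbb X_k$. The choice $\varphi=\vu$ gives (\ref{w3}) as an equality, with $\frac1{2k}\|\vu\|_{L^2}^2$ added to $E$. Hence $E$ and $k^{-1}\|\vu\|_{L^2}^2$ are bounded independently of $k$. Since $\mathbb X_k$ has finite dimension, the solution exists on $[0,T]$.

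Any test function $\varphi$ is the limit in $C^1([0,T]\times\R^3)$ of functions $\varphi_k\in C^1([0,T];\mathbb X_k)$ with a common compact support. Since $V|g(V)|\lesssim G(V)$, the energy bound controls every term of (\ref{w5}) by the $C^1$ norm of the test function. After an integration by parts in time, the term (\ref{a1}) is $O(k^{-1/2})$. The sequence is thus consistent, which proves:

\begin{Theorem}\label{T3}
Assume (\ref{w1}) and (\ref{w2}), and let $(P,R)$ be a regular solution of (\ref{i4}) on $[0,T]$. For every large $N$, problem (\ref{i1})--(\ref{i3}) has a consistent approximation on $[0,T]$.

For any choice of consistent approximations, (\ref{w7}) and (\ref{w8}) hold with $T_N=T$ in the iterated limit $\lim_{N\to\infty}\limsup_{k\to\infty}$.
\end{Theorem}

\noindent{\bf Remark 4.1} {\it Surface tension is essential in step 3 of the proof of Proposition \ref{P2} and in (\ref{p17}). The case $\sigma=0$, as well as viscous and thermal damping, is not covered.}

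\end{document}
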